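\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}

\begin{document}
\title{The optimal order of the fractal uncertainty exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the fractal uncertainty principle of Bourgain--Dyatlov holds with exponent $\exp[-(KC_R)^{K/(1-\delta)}]$ for $\delta$-regular sets with constant $C_R$, and with exponent $\exp[-\exp(K/\nu)]$ for $\nu$-porous sets. Each formula has one exponential fewer than the best earlier bound. Both are optimal up to the value of $K$: the second for small $\nu$, the first for large $C_R$ and $\delta\geq\delta_0>1/2$. The proof replaces the Beurling--Malliavin theorem by a dimension count for time-frequency shifts.
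\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the size of the exponent in the fractal uncertainty principle on the real line. The principle limits how much of a function can lie on one fractal set when its Fourier transform lies on another. Its basic form is the following theorem of Bourgain--Dyatlov \cite{BD}. Regular and porous sets are defined in \S\ref{s:sets}.

\begin{thm}\label{t:bd}
Fix $0<\delta<1$ and $C_R\geq1$. There are $\beta,C>0$ with the following property. If $N\geq1$, and $X\subset[-1,1]$, $Y\subset[-N,N]$ are $\delta$-regular with constant $C_R$, on scales $N^{-1}$ to $1$ and on scales $1$ to $N$ respectively, then for $f\in L^2(\R)$,
\begin{equation}\label{e:fup}
\supp\widehat f\subset Y\quad\Longrightarrow\quad\|f\|_{L^2(X)}\leq CN^{-\beta}\|f\|_{L^2(\R)}.
\end{equation}
\end{thm}

Jin--Zhang \cite{JZ} proved that one may take
\begin{equation}\label{e:jz}
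\beta=\exp\Big[-\exp\Big(K\big(C_R\delta^{-1}(1-\delta)^{-1}\big)^{K(1-\delta)^{-2}}\Big)\Big],
\end{equation}
where $K$ is a universal constant. Our main result removes one exponential.

\begin{thm}\label{t:main}
There is a universal constant $K$ such that:

(a) Theorem \ref{t:bd} holds with $C=2$ and
\begin{equation}\label{e:beta}
\beta=\exp\Big[-(KC_R)^{\frac4{1-\delta}}(1+\log C_R)^6\Big].
\end{equation}

(b) If $X,Y$ are assumed to be $\nu$-porous instead of regular, on the same scales, then \eqref{e:fup} holds with $C=2$ and
\[
\beta=\exp[-\exp(K/\nu)].
\]
\end{thm}

No further exponential can be removed. Let $\beta_{\rm reg}(\delta,C_R)$ and $\beta_{\rm por}(\nu)$ be the suprema of those $\beta$ for which \eqref{e:fup} holds, with some $C$ independent of $N,X,Y$, in the settings (a) and (b) respectively.

\begin{thm}\label{t:sharp}
(a) If $\frac12<\delta<1$ and $C_R\geq16$, then
\[
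\beta_{\rm reg}(\delta,C_R)\leq4\exp\Big[-\tfrac1{16}(C_R/16)^{\frac{2(2\delta-1)}{\delta(1-\delta)}}\Big].
\]

(b) If $0<\nu\leq2^{-14}$, then $\beta_{\rm por}(\nu)\leq\exp[-\exp(1/(K\nu))]$, with $K$ universal.
\end{thm}

Together the two theorems give
\begin{equation}\label{e:order}
\log\log\frac1{\beta_{\rm por}(\nu)}\asymp\frac1\nu,\qquad
\log\log\frac1{\beta_{\rm reg}(\delta,C_R)}\asymp\frac{\log C_R}{1-\delta}.
\end{equation}
The first relation holds for all $\nu\leq2^{-14}$. For each $\delta_0>\frac12$, the second holds uniformly in $\delta\in[\delta_0,1)$ and $C_R\geq C(\delta_0)$. We do not determine the exact power of $C_R$ in $\log(1/\beta_{\rm reg})$. The ratio of our two powers tends to $2$ as $\delta\to1$, but is unbounded as $\delta\to\frac12$.

\subsection{Earlier bounds and spectral gaps}

For $\delta\leq\frac12$, Dyatlov--Jin \cite{DJ2} improved the volume bound $\frac12-\delta$ by a negative power of $C_R$, so the interest of \eqref{e:beta} lies in the range $\delta>\frac12$. There, to our knowledge, \eqref{e:jz} was the best bound valid for all regular sets and all $C_R$. A single exponential was known for arithmetic Cantor sets \cite{DJ1}. For porous sets, Jin--Zhang--Zhang \cite{JZZ}, building on Han--Schlag \cite{HS} and Cohen \cite{C}, obtained
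\[
\beta=\exp\Big[-\exp\Big((K\nu^{-2}|\log\nu|)^{K|\log\nu|/\nu}\Big)\Big].
\]
Their theorem also covers higher dimensions, which we do not treat.

In the opposite direction, Kangabire \cite{Ka} found, for fixed $\delta>\frac12$ and large $M$, Cantor sets in base $M$ of dimension $\delta+o(1)$ with exponent at most $170\exp(-\frac\pi4M^{2\delta-1})$. Theorem \ref{t:sharp}(a) uses his construction, adapted to be uniform in $\delta$. For porous sets those examples give only a single exponential in $1/\nu$, and Theorem \ref{t:sharp}(b) requires a different argument.

Dyatlov--Zahl \cite{DZ} showed that a fractal uncertainty principle for the limit set of a hyperbolic surface gives an essential spectral gap. We therefore obtain the following improvement of \cite[Theorem 1.3]{JZ}.

\begin{thm}\label{t:gap}
Suppose that the limit set of a convex co-compact hyperbolic surface is $\delta$-regular with constant $C_R$ on scales $0$ to $1$, where $0<\delta<1$. Then the Laplacian has finitely many resonances in $\operatorname{Im}\lambda>-\beta$, where $\beta$ is given by \eqref{e:beta} with a larger universal $K$.
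\end{thm}

For $\delta$ near $\frac12$, Cohen--Dyatlov \cite{CD} have proved a much larger gap for such surfaces, independent of $C_R$.

\subsection{Time-frequency shifts and the proof}

The proofs in \cite{BD,JZ,HS,C,JZZ} rest on Beurling--Malliavin multipliers and quasi-analytic continuation. We use neither. Our main step, Theorem \ref{t:step}, assumes only that neighborhoods of $X$ and $Y$ have density at most $1/100$ at one pair of scales.

Suppose that $g$ is very well concentrated near $X$ and $\widehat g$ near $Y$. Consider the span of the translates and modulates of $g$ indexed by a large square in a fine lattice. Since the densities are small, a thin strip along a side of the square accounts for only a small part of the dimension of this span. On the other hand, once $g$ is localized, a small square of shifts satisfies an approximate linear relation. This relation expresses every shift in the large square through those in the four strips. The two facts are incompatible.

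The cost of using the relation is controlled by Theorem \ref{t:twisted}, a lower bound for twisted convolutions. Its proof adapts the commutator argument behind Treves' weighted inequality \cite{Tr}; compare Bombieri's inequality for products of polynomials \cite{BBEM}. Counting the dimension spanned by translates goes back to Amrein--Berthier \cite{AB}, and exact relations between lattice shifts were ruled out by Linnell \cite{Li}. The passage from one scale to \eqref{e:fup} follows \cite[\S3.4]{BD}.

Section \ref{s:prelim} collects preliminary facts, and \S\ref{s:twisted} proves the bound for twisted convolutions. Theorems \ref{t:main}, \ref{t:sharp} and \ref{t:gap} are proved in \S\ref{s:proof}, \S\ref{s:sharp} and \S\ref{s:app}, respectively.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}

We write $e(t)=e^{2\pi it}$ and $\widehat f(\xi)=\F f(\xi)=\int e(-x\xi)f(x)\,dx$. The Fourier multiplier with symbol $\phi$ is $\phi(D)$. Translations and modulations are
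\[
T_sf(x)=f(x-s),\qquad M_tf(x)=e(tx)f(x),\qquad M_tT_s=e(st)T_sM_t.
\]
Norms without subscripts are $L^2$, $\ell^2$ or operator norms, and inner products are linear in the first argument. The sets $X,Y$ are closed, and $X(\rho)=X+[-\rho,\rho]$. The letter $K$ stands for universal constants, not always the same.

For an operator $G\geq0$ of finite rank and $t>0$, let $\cN(G,t)$ be the number of eigenvalues greater than $t$. By the min-max principle, this is the least codimension of a subspace on which $\langle Gh,h\rangle\leq t\|h\|^2$.

\subsection{Regular, porous and sparse sets}\label{s:sets}

A nonempty set $X$ is \emph{$\delta$-regular with constant $C_R$ on scales $\alpha_0$ to $\alpha_1$} if it carries a Borel measure $\mu_X$ such that, for intervals $I$ with $\alpha_0\leq|I|\leq\alpha_1$, we have $\mu_X(I)\leq C_R|I|^\delta$, and also $\mu_X(I)\geq C_R^{-1}|I|^\delta$ when the center of $I$ is in $X$. By \cite[Lemma 2.8]{BD}, such a set has the following property with $C_0=12C_R^2$:
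\begin{equation}\label{e:cover}
\begin{gathered}
\text{if $\rho>0$ and $\alpha_0\leq\rho\leq|I|\leq\alpha_1$, then $X\cap I$ is covered}\\
\text{by at most $C_0(|I|/\rho)^\delta$ intervals of length $\rho$.}
\end{gathered}
\end{equation}
For $0<\nu<1$, a set $X$ is \emph{$\nu$-porous on scales $\alpha_0$ to $\alpha_1$} if each interval $I$ with $\alpha_0\leq|I|\leq\alpha_1$ contains an open interval of length $\nu|I|$ that misses $X$. We work with a common weakening of these notions.

\begin{defi}
Let $L\geq2$ be an integer. A set $X$ is $L$-sparse at scale $\rho>0$ if $|X(\rho)\cap I|\leq|I|/100$ for every interval $I$ of length $L\rho$. It is $L$-sparse on scales $\alpha_0$ to $\alpha_1$ if this holds whenever $\alpha_0\leq\rho\leq\alpha_1/L$.
\end{defi}

\begin{lem}\label{l:sparse}
A set satisfying \eqref{e:cover} with $C_0\geq1$ is $L$-sparse on the same scales with $L=\lceil(500C_0)^{1/(1-\delta)}\rceil$. A $\nu$-porous set is $L$-sparse on the same scales with $L=3^n$, $n=\lceil20/\nu\rceil$.
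\end{lem}

\begin{proof}
Let $|I|=L\rho$. In the first case, $|X(\rho)\cap I|\leq3\rho C_0L^\delta+2\rho\leq|I|/100$.

In the second case, delete from the middle third of $I$ an interval of length $\nu|I|/3$ that misses $X$. Do the same to the two remaining intervals, and continue for $n$ generations. All the middle thirds used have length at least $\rho$. We obtain $2^n$ intervals covering $X\cap I$, of total length $(1-\nu/3)^n|I|$. Hence
\[
|X(\rho)\cap I|/|I|\leq e^{-20/3}+2(2^n+1)3^{-n}\leq1/100.\qedhere
\]
\end{proof}

\subsection{Concentration in time and frequency}

The next two facts are standard. We include proofs to fix the constants.

\begin{lem}\label{l:window}
For $a>0$ and $\mu\geq4$ there is a bounded function $\phi$ with
\[
\|\phi\|=1,\qquad\supp\widehat\phi\subset[-a,a],\qquad\|\phi\|_{L^2(|x|>2\mu/a)}\leq e^{-\mu}.
\]
\end{lem}

\begin{proof}
Normalize $(\sin y/y)^q$, where $q=\lceil\mu\rceil$ and $y=2\pi ax/q$. The $dy$-integral of its square is at least $2\cdot2^{-2q}$ over $|y|\leq1$, and at most $2\cdot6^{-2q}$ over $|y|>6$. The ratio is at most $3^{-2q}\leq e^{-2\mu}$, and $|x|>2\mu/a$ implies $|y|>6$.
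\end{proof}

\begin{lem}\label{l:dim}
For $R\geq1$ there is a subspace $\mathcal V\subset L^2(\R)$ of dimension at most $\lceil60R^2\rceil$ such that for all $h\in L^2(\R)$,
\[
\dist(h,\mathcal V)\leq\|h\|_{L^2(|x|>R)}+\|\widehat h\|_{L^2(|\xi|>R)}+e^{-R^2}\|h\|.
\]
\end{lem}

\begin{proof}
Let $I=[-R,R]$ and $d=\lceil60R^2\rceil$. The first two terms bound $\|h-1_I\F^{-1}1_I\widehat h\|$. Replacing the kernel $e(x\xi)$ of $1_I\F^{-1}1_I$ by the first $d$ terms of its Taylor series changes this operator by at most
\[
2R(2\pi R^2)^d/d!\leq2R(2\pi e/60)^d\leq e^{-R^2}
\]
in Hilbert--Schmidt norm. Take $\mathcal V=\operatorname{span}\{x^j1_I:0\leq j<d\}$.
\end{proof}

\section{An effective lower bound for twisted convolutions}\label{s:twisted}

Here we show that an approximate relation between time-frequency shifts lets the boundary of a square control its interior. Put $Q_n=\{0,\dots,n-1\}^2$. We begin with a bound for a Vandermonde matrix.

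\begin{lem}\label{l:vander}
If $k\geq2$ and $\gamma\geq k^{-2}$, then $(e^{\gamma ij})_{0\leq i,j<k}\geq k^{-5k}\,\mathrm{Id}$.
\end{lem}

\begin{proof}
For $z\in\mathbb C^k$ put $s_r=\sum_jz_jj^r$, with $0^0=1$, and $s=\max_{r<k}|s_r|$. Then
\[
\sum_{i,j}e^{\gamma ij}z_i\bar z_j=\sum_{r\geq0}\frac{\gamma^r}{r!}|s_r|^2\geq\frac{k^{-2k}s^2}{(k-1)!}.
\]
The absolute values of the coefficients of the Lagrange polynomial $\prod_{j\ne i}(t-j)/(i-j)$ sum to at most $k!$. Thus $|z_i|\leq k!\,s$, and the form is at least $k^{-2k}(k!)^{-3}\|z\|^2$.
\end{proof}

For $\theta>0$ and $p\in\Z^2$ define a unitary operator on $\ell^2(\Z^2)$ by
\[
(U_pv)(m)=e(\theta m_2p_1)v(m+p).
\]

\begin{thm}\label{t:twisted}
Let $2\leq k\leq n$ and $\gamma:=2\pi\theta\geq k^{-2}$. Let $\mathcal P=\sum_{p\in Q_k}c_pU_p$, where $\sum|c_p|^2=1$. Then for every $v$ supported in $Q_n$,
\[
\|v\|\leq k^{5k}e^{3\gamma n^2}\|\mathcal Pv\|.
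\]
\end{thm}

\begin{proof}
All operators below act on finitely supported sequences. From $U_pU_q=e(\theta p_2q_1)U_{p+q}$ we get
\[
U_q^*U_p=e^{i\gamma(p_2q_1-p_1q_2)}U_pU_q^*.
\]
Let $E$ be multiplication by $e^{\gamma|m|^2/2}$ and put $V_p=EU_pE^{-1}$. Then
\begin{align*}
V_q^*V_pu(m)&=e^{\gamma(|m-q|^2-|m|^2/2-|m+p-q|^2/2)}\,U_q^*U_pu(m),\\
V_pV_q^*u(m)&=e^{\gamma(-|m+p|^2+|m|^2/2+|m+p-q|^2/2)}\,U_pU_q^*u(m).
\end{align*}
The quotient of the two weights is $e^{2\gamma p\cdot q}$. With $z_p=p_1+ip_2$, it follows that
\begin{equation}\label{e:comm}
V_q^*V_p=e^{\gamma p\cdot q}\,e^{\gamma z_p\bar z_q}\,V_pV_q^*.
\end{equation}
Take $u=Ev$. By \eqref{e:comm},
\[
\|E\mathcal Pv\|^2=\Big\|\sum_pc_pV_pu\Big\|^2=\sum_{p,q\in Q_k}e^{\gamma p\cdot q}H_{pq},\qquad
H_{pq}=e^{\gamma z_p\bar z_q}\,c_p\bar c_q\langle V_q^*u,V_p^*u\rangle.
\]
The matrix $(e^{\gamma z_p\bar z_q})$ is positive semidefinite, as its power series shows. By the Schur product theorem, so is $H$. The real symmetric matrix $(e^{\gamma p\cdot q})$ is the tensor square of the one in Lemma \ref{l:vander}. Therefore
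\[
\|E\mathcal Pv\|^2\geq k^{-10k}\tr H\geq k^{-10k}\sum_p|c_p|^2\|V_p^*u\|^2.
\]
The case $p=q$ of \eqref{e:comm} gives
\[
\|V_p^*u\|^2=e^{-2\gamma|p|^2}\|EU_pv\|^2\geq e^{-4\gamma n^2}\|v\|^2.
\]
Finally, $|m|^2\leq2n^2$ on the support of $\mathcal Pv$, so $\|E\mathcal Pv\|^2\leq e^{2\gamma n^2}\|\mathcal Pv\|^2$.
\end{proof}

Now fix $\tau>0$ and $g\in L^2(\R)$. For $m\in\Z^2$ and finite $A\subset\Z^2$ put
\begin{equation}\label{e:GA}
S_m=T_{\tau m_1}M_{\tau m_2},\qquad G_Ah=\sum_{m\in A}\langle h,S_mg\rangle S_mg.
\end{equation}
Then $S_mS_p=e(\tau^2m_2p_1)S_{m+p}$, and hence $G_{A+m}=S_mG_AS_m^*$.

\begin{lem}\label{l:frame}
Let $k\geq2$, $n\geq3k$ and $k\tau\geq1$. Put $Q'=\{k,\dots,n-k-1\}^2$ and $F=Q_n\setminus Q'$. If $P=\sum_{p\in Q_k}c_pS_p$ with $\sum|c_p|^2=1$, then
\[
G_{Q_n}\leq\Theta\big(G_F+\|Pg\|^2\,\mathrm{Id}\big),\qquad\Theta=3n^2k^{10k}e^{12\pi\tau^2n^2}.
\]
\end{lem}

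\begin{proof}
Take $\theta=\tau^2$ and $\mathcal P=\sum c_pU_p$. For $\|h\|=1$ let $\Lambda(m)=\langle S_mg,h\rangle$, so that $\mathcal P\Lambda(m)=\langle S_mPg,h\rangle$. Put $v=1_{Q'}\Lambda$. The sequence $\mathcal Pv$ is supported in $Q_{n-k}$, where it equals $\mathcal P\Lambda-\mathcal P(1_F\Lambda)$. Since $\|\mathcal P\|\leq k\leq n$,
\[
\|\mathcal Pv\|\leq n\|Pg\|+n\|1_F\Lambda\|.
\]
We have $\langle G_Fh,h\rangle=\|1_F\Lambda\|^2$ and $\langle G_{Q_n}h,h\rangle=\|v\|^2+\|1_F\Lambda\|^2$. Apply Theorem \ref{t:twisted} to $v$.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

By Lemma \ref{l:sparse}, both parts of Theorem \ref{t:main} follow from the next statement, in which $X$ and $Y$ may be unbounded. For part (a), note that $(1-\delta)^{-6}\leq K^{1/(1-\delta)}$.

\begin{thm}\label{t:sparse}
If $X$ is $L$-sparse on scales $N^{-1}$ to $1$ and $Y$ is $L$-sparse on scales $1$ to $N$, then \eqref{e:fup} holds with $C=2$ and $\beta=\exp(-KL^2\log^6L)$.
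\end{thm}

Throughout this section,
\begin{equation}\label{e:param}
a=K_0\log^2L,\qquad\mu=a^3L^2,\qquad\varepsilon=e^{-\mu},
\end{equation}
where $K_0\geq10$ is a universal constant, fixed at the end of \S\ref{s:step}. In particular $a\geq4$ and $4La\leq\mu/a$.

\subsection{A localized function adapted to the sets}

\begin{lem}\label{l:local}
Suppose that $\|f\|=1$, $\supp\widehat f\subset Y(a)$ and $\|f\|_{L^2(\R\setminus X(a))}\leq\varepsilon$. Then there are $s,t\in\R$ and a function $g$ with $\|g\|=1$ and $\supp\widehat g\subset Y(2a)$, such that each of
\begin{equation}\label{e:three}
\|g\|_{L^2(\R\setminus X(2a))},\qquad\|g\|_{L^2(|x-s|>3\mu/a)},\qquad\|\widehat g\|_{L^2(|\xi-t|>3\mu/a)}
\end{equation}
is at most $2\varepsilon$.
\end{lem}

\begin{proof}
With $\phi$ from Lemma \ref{l:window}, let $g_{s,t}=\phi(D-t)\big(\phi(\cdot-s)f\big)$. Its Fourier transform is supported in $Y(2a)$. The map $f\mapsto(g_{s,t})$ is an isometry from $L^2(\R)$ into $L^2(\R^2;L^2(\R))$.

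The operator $\phi(D-t)$ is convolution with a function supported in $[-a,a]$. Thus, outside $X(2a)$, the function $g_{s,t}$ depends only on the values of $f$ outside $X(a)$. On $|x-s|>3\mu/a$, it depends only on the values of $\phi(\cdot-s)f$ on $|x-s|>2\mu/a$. Also, $\widehat g_{s,t}$ contains the factor $\phi(\xi-t)$. So for $g=g_{s,t}$, the square of each quantity in \eqref{e:three} has $ds\,dt$-integral at most $\varepsilon^2$. Hence for some $(s,t)$ the sum of the three squares is less than $4\varepsilon^2\|g_{s,t}\|^2$. Normalize this $g_{s,t}$.
\end{proof}

\subsection{The iterative step}\label{s:step}

\begin{thm}\label{t:step}
Let $X$ be $L$-sparse at scale $\rho$ and $Y$ be $L$-sparse at scale $\rho'$, where $\rho\rho'=16a^2$. Then for $f\in L^2(\R)$,
\[
\supp\widehat f\subset Y(\rho'/4)\quad\Longrightarrow\quad\|f\|_{L^2(\R\setminus X(\rho/4))}\geq\varepsilon\|f\|.
\]
\end{thm}

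\begin{proof}
By a dilation we may assume $\rho=\rho'=4a$. Suppose that the conclusion fails, and take $g$ from Lemma \ref{l:local}. After translating $X$ and $Y$ and shifting $g$ accordingly, we may assume $s=t=0$. Put
\[
k=\lceil32\mu/a\rceil,\qquad\tau=a/k,\qquad\ell=4L,\qquad n=\ell k,\qquad t_*=100n^2\varepsilon^2.
\]
We use the notation \eqref{e:GA} and write $G=G_{Q_n}$.

\smallskip
\emph{Step 1: an upper bound and a relation.}
Apply Lemma \ref{l:dim} with $R=4\mu/a$. Then $\dim\mathcal V<k^2$ and $e^{-R^2}\leq\varepsilon$. Since $n\tau=4La\leq\mu/a$, we have $\dist(S_mg,\mathcal V)\leq5\varepsilon$ for all $m\in Q_n$. Thus $\langle Gh,h\rangle\leq25n^2\varepsilon^2\|h\|^2$ for $h\perp\mathcal V$, and so
\begin{equation}\label{e:upper}
\cN(G,t)<k^2\qquad\text{for }t\geq t_*.
\end{equation}
Moreover, the projections onto $\mathcal V$ of the $k^2$ functions $S_pg$, $p\in Q_k$, are linearly dependent. This gives an operator $P$ as in Lemma \ref{l:frame} with $\|Pg\|^2\leq25k^2\varepsilon^2\leq t_*$.

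\smallskip
\emph{Step 2: four strips control the square.}
Let
\[
A_1=\{0,\dots,k-1\}\times\{0,\dots,n-1\},\qquad A_2=\{0,\dots,n-1\}\times\{0,\dots,k-1\}.
\]
The set $F$ is covered by two translates of $A_1$ and two of $A_2$. The corresponding operators are unitarily equivalent to $G_{A_1}$ and $G_{A_2}$. Lemma \ref{l:frame} and the min-max principle give
\begin{equation}\label{e:strips}
\cN(G,5\Theta t)\leq2\cN(G_{A_1},t)+2\cN(G_{A_2},t)\qquad\text{for }t\geq t_*.
\end{equation}

\smallskip
\emph{Step 3: each strip has small dimension.}
We claim that
\begin{equation}\label{e:spread}
16\,\cN(G_{A_i},t)\leq\cN(G,t/2)\qquad\text{for }t\geq t_*,\quad i=1,2.
\end{equation}
Let $\Pi$ be the spectral projection of $G_{A_1}$ for $(t,\infty)$, and let $r$ be its rank. Then $t\Pi\leq G_{A_1}$. For $m\in A_1$ the function $S_mg$ has norm at most $2\varepsilon$ outside $X(3a)$. Hence $\|\Pi1_{\R\setminus X(3a)}\|^2\leq4kn\varepsilon^2/t$, which implies
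\[
\Pi\leq2\cdot1_{X(3a)}+(8kn\varepsilon^2/t)\,\mathrm{Id}.
\]
Put $\Sigma=\sum_{j=0}^{\ell-1}T_{ja}\Pi T_{-ja}$. The sets $A_1+(jk,0)$ partition $Q_n$, so $t\Sigma\leq G$.

Fix $x\in\R$. If $x-ja\in X(3a)$, then $[x-ja,x-ja+a]\subset X(4a)$. For $0\leq j<\ell$ these intervals tile an interval of length $4aL$. By sparseness, at most $\ell/100$ such $j$ satisfy $x-ja\in X(3a)$. As $\ell\geq8$,
\[
\|\Sigma\|\leq\ell/50+8n^2\varepsilon^2/t\leq\ell/32.
\]
The operator $\Sigma$ has trace $\ell r$ and rank at most $\ell r$. Therefore
\[
\ell r\leq\frac\ell{32}\,\cN(\Sigma,\tfrac12)+\frac{\ell r}2,
\]
and $\cN(G,t/2)\geq\cN(\Sigma,\frac12)\geq16r$. This is \eqref{e:spread} for $i=1$. For $m\in A_2$ the Fourier transform of $S_mg$ is supported in $Y(3a)$. The same argument on the Fourier side, with $M_{ja}$ in place of $T_{ja}$, gives the case $i=2$.

\smallskip
\emph{Step 4: the contradiction.}
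By \eqref{e:strips} and \eqref{e:spread},
\[
\cN(G,t/2)\geq4\,\cN(G,5\Theta t)\qquad\text{for }t\geq t_*.
\]
Let $t_j=\frac12(10\Theta)^{-j}$ and $J=\lceil\log_2k\rceil$. Since $\|g\|=1$, we have $\cN(G,t_0)\geq1$. If $t_J\geq t_*$, induction gives $\cN(G,t_J)\geq4^J\geq k^2$, contrary to \eqref{e:upper}.

It remains to check that $t_J\geq t_*$, that is, $200n^2(10\Theta)^J\leq e^{2\mu}$. We have $k\leq33\mu/a$ and $\tau^2n^2=16\mu/a$, while $J$ and $\log n$ are at most $K\log\mu$. Also $\log\mu\leq K\log K_0\log L$ by \eqref{e:param}. Thus, with $K$ independent of $K_0$,
\[
\log\big(200n^2(10\Theta)^J\big)\leq K\,\frac{\mu\log^2\mu}a\leq K\,\frac{\log^2K_0}{K_0}\,\mu.
\]
Fix $K_0$ so large that the right side is at most $2\mu$.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem \ref{t:sparse}]
Let $B=16\varepsilon^{-2}$, so that $B\geq16a^2L$, and let
\[
J=\max(0,\lfloor\log N/\log B\rfloor-1).
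\]
For $1\leq j\leq J$, the set $X$ is $L$-sparse at scale $\rho_j=16a^2B^{-j}$, and $Y$ is $L$-sparse at scale $\rho_j'=B^j$. Put $\Omega_j=B^{j+1}/8$ and
\[
\Psi_j=1_{X(\rho_j/8)}*\frac{\sin^2(\pi\Omega_jx)}{\pi^2\Omega_jx^2}.
\]
The Fej\'er kernel here has integral $1$ and Fourier support $[-\Omega_j,\Omega_j]$. Its mass on $|x|>\rho_j/8$ is at most $16/(\pi^2\Omega_j\rho_j)\leq1/B$. Hence $0\leq\Psi_j\leq1$, with $\Psi_j\geq1-1/B$ on $X$ and $\Psi_j\leq\frac12$ outside $X(\rho_j/4)$.

Given $f$ with $\supp\widehat f\subset Y$, put $f_1=f$ and $f_{j+1}=\Psi_jf_j$. Since $\sum_{i<j}\Omega_i\leq\rho_j'/4$, we have $\supp\widehat f_j\subset Y(\rho'_j/4)$. Theorem \ref{t:step} gives $\|f_{j+1}\|^2\leq(1-\frac34\varepsilon^2)\|f_j\|^2$. Consequently
\[
\|f\|_{L^2(X)}\leq(1-1/B)^{-J}\|f_{J+1}\|\leq e^{-J\varepsilon^2/4}\|f\|\leq2N^{-\varepsilon^2/(4\log B)}\|f\|.
\]
Finally, $\varepsilon^2/(4\log B)\geq e^{-3\mu}$ and $\mu=K_0^3L^2\log^6L$.
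\end{proof}

\section{Sharpness of the exponent}\label{s:sharp}

\subsection{Discrete sets}

Let $\F_N$ be the unitary matrix $(N^{-1/2}e(-xy/N))$ on $\Z_N=\{0,\dots,N-1\}$. For $\cX,\cY\subset\Z_N$ put
\begin{equation}\label{e:XY}
r_N(\cX,\cY)=\|1_\cY\F_N1_\cX\|,\qquad X=N^{-1}(\cX+[0,1]),\qquad Y=\cY+[0,1].
\end{equation}
The estimate \eqref{e:fup} says that $\|1_Y\F1_X\|\leq CN^{-\beta}$. The second inequality below is a converse to the submultiplicativity in \cite{DJ1}.

\begin{lem}\label{l:discrete}
We have $\|1_Y\F1_X\|\geq e^{-4\pi}r_N(\cX,\cY)$. If $\cX_i,\cY_i\subset\Z_{N_i}$, then
\[
r_{N_1N_2}(N_2\cX_1+\cX_2,\ \cY_1+N_1\cY_2)\geq e^{-2\pi}\,r_{N_1}(\cX_1,\cY_1)\,r_{N_2}(\cX_2,\cY_2).
\]
\end{lem}

\begin{proof}
Multiplying a kernel by $e(\alpha(x)\alpha'(\xi))$, where $|\alpha|,|\alpha'|\leq1$, increases the operator norm by a factor at most $e^{2\pi}$. This follows by expanding the exponential. For the first claim write $x=(j+s)/N$ and $\xi=l+t$ with $s,t\in[0,1)$. The kernel
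\[
e(-jl/N)=e(-x\xi)\,e(jt/N)\,e(s\xi/N)
\]
has norm $r_N(\cX,\cY)$ from $L^2(X)$ to $L^2(Y)$. For the second claim, multiplying the matrix by $e(x_2y_1/(N_1N_2))$ turns it into the tensor product of the two smaller matrices.
\end{proof}

Both examples use the polynomial $P_{b,q}(z)=(b^{-1}\sum_{j=0}^{b-1}z^j)^q$, of degree less than $bq$. With $|t|_{\mathbb T}=\dist(t,\Z)$, it satisfies
\begin{equation}\label{e:peak}
|P_{b,q}(e(t))|\leq(2b|t|_{\mathbb T})^{-q},\qquad|P_{b,q}(e(t))|\geq2^{-q}\quad\text{if }|t|_{\mathbb T}\leq\frac1{2b}.
\end{equation}

\subsection{Regular sets}

\begin{proof}[Proof of Theorem \ref{t:sharp}(a)]
We use product functions as in \cite{Ka}. Put
\[
\ell=\Big\lfloor\frac2\delta\log_2\frac{C_R}8\Big\rfloor\geq2,\qquad s_i=\Big\lfloor\frac{i\ell}{1-\delta}\Big\rfloor,\qquad N_i=2^{s_i-s_{i-1}},
\]
and $\mathcal A_i=\{0,\dots,2^{-\ell}N_i-1\}$. For $k\geq1$ let $N=N_1\cdots N_k$ and
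\[
\cX=\Big\{\sum_ix_iN_{i+1}\cdots N_k:x_i\in\mathcal A_i\Big\},\qquad
\cY=\Big\{\sum_iy_iN_1\cdots N_{i-1}:y_i\in\mathcal A_i\Big\}.
\]

Each of the sets $X$ and $N^{-1}Y$ from \eqref{e:XY} is obtained from $[0,1]$ by requiring the first $\ell$ binary digits in each of $k$ blocks to vanish. For $j\leq s_k$, the number of prescribed digits among the first $j$ lies between $(1-\delta)j-1$ and $(1-\delta)j+\delta\ell+1$. Give the set the multiple of Lebesgue measure with total mass $2^{-\delta\ell/2}$. A dyadic interval $I$ with $N^{-1}\leq|I|\leq1$ then has either mass zero or mass within a factor $2^{\delta\ell/2+1}$ of $|I|^\delta$. Passing to arbitrary intervals costs a factor at most $4$. Thus $X$ and $Y$ are $\delta$-regular on the required scales, with constant $8\cdot2^{\delta\ell/2}\leq C_R$.

Let $W=\frac1{16}2^{\ell(2\delta-1)/(1-\delta)}$. Since $2^\ell\geq(C_R/16)^{2/\delta}$, it suffices to prove $\beta_{\rm reg}\leq4e^{-W}$. The trivial bound $r_N\geq N^{-1/2}$ gives $\beta_{\rm reg}\leq\frac12$, so we may assume $W\geq2$. Put $w=2^{-\ell-1}$, $b=2^{\ell+3}$ and $q_i=2^{-2\ell-3}N_i$. Then $q_i$ is an integer and $q_i\geq W$. Define a unit vector $v_i$, supported in $\mathcal A_i$, by
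\[
h_i(t):=N_i^{-1/2}\sum_xv_i(x)e(-xt)=c_iP_{b,q_i}(e(w-t)),\qquad c_i>0.
\]
For $\sigma\in[0,1)$ the numbers $|h_i((y+\sigma)/N_i)|^2$, $y\in\Z_{N_i}$, sum to $1$. By \eqref{e:peak}, this gives $c_i^2(N_i/b)4^{-q_i}\leq1$. If $y\notin\mathcal A_i$, then $|(y+\sigma)/N_i-w|_{\mathbb T}\geq w$. These $y$ therefore contribute at most
\[
2c_i^2\sum_{j\geq0}(8+2bj/N_i)^{-2q_i}\leq10c_i^2(N_i/b)64^{-q_i}\leq10\cdot16^{-q_i}\leq e^{-W}.
\]

The unit vector $u(x)=\prod_iv_i(x_i)$ is supported in $\cX$, and
\[
\F_Nu(y)=\prod_ih_i\big((y_i+\sigma_i)/N_i\big),
\]
where $\sigma_i\in[0,1)$ depends only on $y_1,\dots,y_{i-1}$. Summing $|\F_Nu|^2$ over $y_k$, then $y_{k-1}$, and so on, we get
\[
r_N(\cX,\cY)\geq(1-e^{-W})^{k/2}\geq N^{-e^{-W}}.
\]
Apply Lemma \ref{l:discrete} and let $k\to\infty$.
\end{proof}

\subsection{Porous sets}

A porous set needs holes at every scale. We impose them as overlapping linear conditions and show that these have a common solution. The count in Step 1 is the one-dimensional case of the quantum Lov\'asz local lemma of Ambainis--Kempe--Sattath \cite{AKS}.

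\begin{proof}[Proof of Theorem \ref{t:sharp}(b)]
Choose $m\geq12$ with $2^{-m-3}<\nu\leq2^{-m-2}$, and put
\[
d=2^{m-7},\qquad q=2^{d-2m}\geq2^{d/4},\qquad n=2^q.
\]
Let $\cW_s\subset\Z_{2^s}$ consist of the numbers with no $m$ consecutive binary digits equal to $1$.

\smallskip
\emph{Step 1: a common solution.}
Number the digits of $x\in\Z_{2^n}$ from $1$ to $n$, starting with the least significant. For $0\leq j\leq n-m$ put $d_j=\min(d,n-j)$, and let $y\in\Z_{2^{d_j}}$ be the number formed by the digits $j+1,\dots,j+d_j$. Say that $u\in\ell^2(\Z_{2^n})$ satisfies \emph{condition $j$} if, for every choice of the other digits, the resulting function of $y$ has these two properties:
\begin{itemize}
\item it vanishes when the lowest $m$ digits of $y$ all equal $1$;
\item its discrete Fourier transform vanishes at all $l$ with $|2^{-d_j}l|_{\mathbb T}<8\cdot2^{-m}$.
\end{itemize}
These are at most $\eta2^{d_j}$ linear equations on a function of $y$, where $\eta=17\cdot2^{-m}$.

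Let $H_j$ be the space of $u$ satisfying all conditions with index less than $j$; for $j\leq0$ it is the whole space. Conditions with index at most $j-d$ involve only the digits $1,\dots,j$, so they act on different tensor factors from condition $j$. Thus condition $j$ defines a subspace of codimension at most $\eta\dim H_{j-d+1}$ in $H_{j-d+1}$. Since $H_j\subset H_{j-d+1}$,
\[
\dim H_{j+1}\geq\dim H_j-\eta\dim H_{j-d+1}.
\]
As $(1-2\eta)^d\geq1-2\eta d\geq\frac12$, induction gives $\dim H_{j+1}\geq(1-2\eta)\dim H_j>0$. Hence some unit vector $u$ satisfies all the conditions. It is supported in $\cW_n$.

\smallskip
\emph{Step 2: the Fourier transform of $u$.}
Fix $j$. Let $Z$ be translation by $2^j$ on $\Z_{2^n}$. Let $Z'$ be the shift $y\mapsto y+1\bmod2^{d_j}$ that leaves the other digits fixed. If $j+d_j=n$, then $Z=Z'$. Otherwise $d_j=d$, and $y<2^d-2^{d-m}$ on $\cW_n$, so adding at most $2^{d-m}$ to $y$ causes no carry out of the block. In both cases
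\[
P(Z)u=P(Z')u,\qquad P=P_{2^{m-1},q},
\]
because $\deg P<2^{d-m}$. By condition $j$ and \eqref{e:peak}, $\|P(Z')u\|\leq8^{-q}$. On the Fourier side, $P(Z)$ is multiplication by $P(e(-2^{j-n}\xi))$. Using \eqref{e:peak} again,
\[
\sum_{\xi:\ |2^{j-n}\xi|_{\mathbb T}\leq2^{-m}}|\F_{2^n}u(\xi)|^2\leq16^{-q}.
\]
Every $\xi\notin\cW_n$ occurs in this sum for some $j$. Therefore $r_{2^n}(\cW_n,\cW_n)^2\geq1-n16^{-q}\geq\frac12$.

\smallskip
\emph{Step 3: arbitrarily many scales.}
By Step 2, $r_{2^{n+1}}(\cW_n,2\cW_n)\geq\frac12$. Concatenate $k$ copies of this pair using Lemma \ref{l:discrete}. The extra zero digit in each block prevents runs of ones from joining. With $s=k(n+1)$ and $N=2^s$, we obtain
\begin{equation}\label{e:long}
r_N(\cW_s,\cW_s)\geq(e^{-2\pi}/2)^k\geq N^{-11/n}.
\end{equation}

Define $X,Y$ by \eqref{e:XY} with $\cX=\cY=\cW_s$, and put $\kappa=2^{m+2}$. An interval $I$ with $\kappa/N\leq|I|\leq1$ contains a dyadic interval of length at least $|I|/4$. Divide the latter into $2^m$ equal parts; the interior of the last part misses $X$. So $X$ is $\nu$-porous on scales $\kappa/N$ to $1$, and $Y=NX$ on scales $\kappa$ to $N$.

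With $N'=N/\kappa^2$, the sets $\kappa X$ and $\kappa^{-1}Y$ are then $\nu$-porous on scales $1/N'$ to $1$ and $1$ to $N'$. They are unions of $\kappa$ pieces of diameter at most $1$ and $N'$, respectively. If \eqref{e:fup} holds for $\nu$-porous sets with exponent $\beta$, applying it to translates of these pieces gives $\|1_Y\F1_X\|=O(N^{-\beta})$ as $k\to\infty$. By \eqref{e:long} and Lemma \ref{l:discrete},
\[
\beta_{\rm por}(\nu)\leq11/n\leq11\cdot2^{-2^{d/4}}.
\]
This proves the claim, since $d\geq\max(32,2^{-10}/\nu)$.
\end{proof}

\section{General phases and an application}\label{s:app}

\subsection{Fourier integral operators}

The reduction below is that of \cite[\S4]{BD}. We repeat it to show that the form of \eqref{e:beta} is preserved.

\begin{thm}\label{t:fio}
Let $U\subset\R^2$ be open, $b\in C_0^\infty(U)$, and $\Phi\in C^\infty(U;\R)$ with $\partial^2_{xy}\Phi$ nowhere zero. Put
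\[
B_hf(x)=h^{-1/2}\int e^{i\Phi(x,y)/h}b(x,y)f(y)\,dy.
\]
Let $X,Y$ be $\delta$-regular with constant $C_R$ on scales $0$ to $1$, where $0<\delta<1$. Then for $\frac34<\rho<1$, and with $\beta$ given by \eqref{e:beta} for a suitable universal $K$,
\[
\|1_{X(h^\rho)}B_h1_{Y(h^\rho)}\|=O\big(h^{(\rho-3/4)\beta}\big)\qquad\text{as }h\to0.
\]
\end{thm}

\begin{proof}
By a partition of unity, assume that $b$ is supported inside a compact rectangle $I\times J\subset U$ on which $c\leq|\partial_{xy}^2\Phi|\leq2c$ for some $c>0$. Take a smooth $\chi$, equal to $1$ on $X(h^\rho)$ and supported in $X(h^{1/4})$, with $\partial^j\chi=O(h^{-j/4})$. Cut $J$ into consecutive intervals $J_l$ of length $h^{1/2}$, the last possibly shorter, and put $B_l=\chi B_h1_{J_l\cap Y(h^\rho)}$.

If $|l-l'|\geq2$, each integration by parts in $x$ in the kernel of $B_l^*B_{l'}$ gains a factor $h^{1/4}$. Hence
\[
\Big\|\sum_lB_l\Big\|^2\leq3\max_l\|B_l\|^2+O(h^\infty).
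\]
Fix $y_l\in J_l$, and put $\kappa(x)=\partial_y\Phi(x,y_l)$ and $y=y_l+h^{1/2}s$. Then
\[
\Phi(x,y)=\Phi(x,y_l)+\kappa(x)(y-y_l)+hR(x,s),
\]
where $R$ has uniformly bounded derivatives for $|s|\leq2$. Multiply $e^{iR}b$ by a cutoff in $s$ equal to $1$ on $[-1,1]$, and expand it in a Fourier series in $s$. The sup norms in $x$ of the coefficients are uniformly summable. Changing variables, we get $\|B_l\|\leq C\|1_{X'}\F^{-1}1_{Y'}\|$, where
\[
X'=h^{\rho-1}\kappa\big(I\cap X(h^{1/4})\big),\qquad Y'=\frac{Y(h^\rho)-y_l}{2\pi h^\rho}.
\]
The $r$-neighborhoods of $X$ and $Y$ satisfy \eqref{e:cover} on scales $r$ to $\frac13$ with $C_0=KC_R^2$, and $c\leq|\kappa'|\leq2c$. Put $N=h^{3/4-\rho}/(2c)$. For small $h$, it follows that $X'$ and $Y'$ satisfy \eqref{e:cover} with $C_0=KC_R^2$ on scales $N^{-1}$ to $1$ and $1$ to $N$, respectively. Apply Lemma \ref{l:sparse} and Theorem \ref{t:sparse}.
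\end{proof}

\subsection{Convex co-compact hyperbolic surfaces}

\begin{proof}[Proof of Theorem \ref{t:gap}]
Let $\Lambda\subset\mathbb S^1$ be the limit set. For smooth $\chi$ supported away from the diagonal of $\mathbb S^1\times\mathbb S^1$, let $B_\chi$ have kernel $(2\pi h)^{-1/2}|y-y'|^{2i/h}\chi(y,y')$. We use the following criterion \cite[Theorem 3]{DZ}. Suppose that for each $\epsilon>0$ there is $\rho\in(0,1)$ such that, for all $\chi$ and $C_1$,
\[
\|1_{\Lambda(C_1h^\rho)}B_\chi1_{\Lambda(C_1h^\rho)}\|=O(h^{\beta'-\epsilon}).
\]
Then for each $\epsilon>0$ there are finitely many resonances in $\operatorname{Im}\lambda>-\beta'+\epsilon$.

In angular coordinates the phase $2\log|y-y'|$ has nonzero mixed derivative. Theorem \ref{t:fio}, with $\rho$ decreased slightly to absorb $C_1$, verifies the criterion with $\beta'=\beta/4$. This gives a gap of size $\beta/5$, and the factor $5$ is absorbed by increasing $K$.
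\end{proof}

\end{document}
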